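\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CO}{\mathcal{C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\coker}{coker}
\newcommand{\fin}{\nolinebreak\hfill$\Box$\medskip}

\begin{document}
\title{\bf On the number of components of the moduli spaces of
instanton bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the number of irreducible components of the moduli space
of rank 2 instanton bundles on $\PP_3$ tends to infinity with the second
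Chern class $n$. For every $n$ there are more than $\sqrt n/448$
components of pairwise distinct dimensions. Every number between $0$
and $n^{3/2}/32$ is within $12n$ of the dimension of a component.
\end{abstract}
\tableofcontents

\section*{Introduction}

Let $I_n$ be the moduli space of $n$-instantons, that is, of rank 2
vector bundles $E$ on $\PP_3(\CC)$ with $c_1=0$, $c_2=n$ and
$h^0E=h^1E(-2)=0$. Its irreducible components have dimension at least
$8n-3$, and the one containing the 't~Hooft bundles has exactly this
dimension (Cf [H]).

The space $I_n$ is smooth and irreducible for $n\leq 4$ (Cf [H], [E-S],
[Ba], [LeP]). The main theorem of Han [Han] is that the same holds for
$I_5$; see also [K-O] and [C-T-T]. We study here the components of $I_n$
for arbitrary $n$. We show that there is no bound on their number, and
that their dimensions are spread over an interval whose length has order
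$n^{3/2}$.
\begin{description}
\item[Theorem \ref{main}] {\it For every $n\geq 1$ and every real number
$t$ with $0\leq t\leq n^{3/2}/32$, the space $I_n$ has an irreducible
component $\CO$ such that
$$t-2n\leq \dim\CO<t+12n .$$}
\item[Corollary \ref{number}] {\it For every $n\geq 1$, the space $I_n$
has more than $\sqrt n/448$ irreducible components of pairwise distinct
dimensions.}
\end{description}

These statements contradict published ones. Tikhomirov ([Ti1], [Ti2])
states that $I_n$ is irreducible for all $n$. Jardim and Verbitsky [J-V]
state that it is smooth of dimension $8n-3$ for all $n$. By the theorem
above, both assertions fail for large $n$; an explicit value is given in
\ref{explicit}. We have not located the steps at which their arguments
fail, and we use none of their results. The bundles responsible for the
contradiction are given in \S\ref{planes} by matrices that can be
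checked by hand.

Two earlier results are close to ours. Ein [Ein] showed that the moduli
spaces of all stable rank 2 bundles on $\PP_3$ have an unbounded number
of components, by means of bundles which are not instantons. Tyurin
observed that the equations of instanton monads have components of
excess dimension if degenerate solutions are allowed (Cf [C-T-T], \S2).
We need both the vanishing of $h^1E(-2)$ and local freeness.

\bigskip
A large family of instantons gives only a lower bound for the dimension
of a component containing it, and several such families could lie in one
component. To separate components we need upper bounds. We obtain them,
without describing any component, by degenerating the monad of an
instanton to the direct sum of a smaller monad and a complex supported
on a plane or a quadric.

In \S\ref{complexes} we bound the local dimension at such a direct sum,
and we describe a way to enlarge a self-dual monad. It is the inverse of
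reduction by an isotropic subcomplex, of which the induction step of
[C-T-T] is a special case. As in Barth's method [Ba], we fix a part of
the matrix and solve linear equations for the rest.

In \S\ref{planes} we attach to $d$ general planes a component of
$I_{d(d-2)}$. Its dimension $\delta_d$ is at least $\binom d3-7d$, and
it increases by at most $5(d+4)^2$ when a plane is added.

In \S\ref{quadric} we pass from any component of $I_m$ to a component of
$I_n$, for $n\geq 3m$ of the same parity as $m$, changing the dimension
by at most $8n$. We use the line bundles on a quadric which occur in the
description of special 't~Hooft bundles by Hirschowitz and Narasimhan
[H-N]. The theorem is deduced in \S\ref{applications}, where we also say
what the method leaves open.

\section*{Notations:}

We write $\OO=\OO_{\PP_3}$ and $S_k=H^0\OO(k)$. If $U$ is a vector
space, $U(k)$ stands for $U\otimes\OO(k)$. The transpose of a matrix $a$
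is $a^t$. The groups $\Ext^i$ are taken in the derived category of
$\PP_3$, and $\hom$, $\ext^i$ denote dimensions.

If $E$ is an $n$-instanton and $P$ is any plane, then $h^0E_P(-1)=0$,
because $h^0E(-1)=h^1E(-2)=0$. So $E_P$ is semi-stable. By the
Grauert--M\"ulich theorem (Cf [O-S-S]), $E$ is trivial on a general line
of $P$. Restricting to such a line and using $\chi E_P(1)=6-n$, we get
\begin{equation}\label{plane}
h^0E_P\leq 2,\qquad h^0E_P(1)\leq 6,\qquad h^1E_P(1)\leq n .
\end{equation}

\section{Self-dual complexes}\label{complexes}

\subsection{The local dimension $\delta$}

A {\it linear complex} is a complex $A^{-1}(-1)\to A^0\otimes\OO\to
A^1(1)$ in degrees $-1,0,1$, where the $A^p$ are vector spaces. No
exactness is required. The dual $A^\vee$ is again a linear complex. The
sheaves $\OO(-1)$ and $\OO(-2)$ have no cohomology, and $\OO,\OO(1),
\OO(2)$ have no higher cohomology. So for two linear complexes,
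$\Ext^i(A,B)$ is the cohomology of the complex
$$C^i(A,B)=\bigoplus_p\Hom(A^p,B^{p+i})\otimes S_i,\qquad i=0,1,2 .$$
In particular $\Hom(A,B)$ is the space of morphisms of complexes.

Let $H$ be a vector space, and let $W$ be a symplectic vector space with
skew isomorphism $J:W^*\to W$. A matrix of linear forms
$\beta:W\otimes\OO\to H(1)$ such that $\beta J\beta^t=0$ defines a {\it
self-dual complex}
$$H^*(-1)\stackrel{J\beta^t}{\longrightarrow}W\otimes\OO
\stackrel{\beta}{\longrightarrow}H(1)$$
of rank $\dim W-2\dim H$. Let $\MM_n$ be the variety of all such $\beta$
with $\dim H=n$ and $\dim W=2n+2$. The connected group
$G_n=GL(H)\times Sp(W)$ acts on it. Let $\MM_n^0$ be the open subset
where $\beta$ is a surjection of sheaves.

For $n\geq1$ and $\beta\in\MM_n^0$, the cohomology $E$ of the complex is
a rank 2 bundle with $c_1=0$, $c_2=n$ and $h^0E(-1)=h^1E(-2)=0$. It is
an instanton. Indeed, a non zero section of $E$ would vanish on a curve
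$Z$ with $\omega_Z=\OO_Z(-4)$ and $h^0\OO_Z(-2)=h^1E(-2)=0$. But for an
integral curve $C\subset Z$, the subsheaf $\omega_C(2)$ of $\OO_Z(-2)$
has sections.

We use the following theorem of Barth and Hulek ([Ba-Hu]; see also
[M-T]): {\it the morphism $\MM_n^0\to I_n$ is surjective, and it is a
principal bundle under $G_n/\{\pm1\}$.} We denote an instanton and its
complex by the same letter. For any $B\in\MM_n$, put
$$\delta(B)=\dim_B\MM_n-\dim G_n .$$
The function $\delta$ is $G_n$-invariant and upper semicontinuous. If
$B$ is an instanton, $\delta(B)$ is the largest dimension of a component
of $I_n$ through $B$.

\begin{lemma}\label{sum}
Let $B\in\MM_m$, and let $\Theta$ be a self-dual complex of rank $0$.
Then
$$\delta(B\oplus\Theta)\leq\delta(B)+\ext^1(B,\Theta)
+\ext^1(\Theta,\Theta).$$
\end{lemma}

Let $\beta\in\MM_n$ be the block diagonal matrix of $B\oplus\Theta$. The
differentials at $\beta$ of the action and of the equation form a
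complex
$$D^0={\rm Lie}\,G_n\longrightarrow D^1=\Hom(W,H)\otimes S_1
\longrightarrow D^2=\Lambda^2H\otimes S_2 .$$
It is the part of $C^\bullet(B\oplus\Theta,B\oplus\Theta)$ fixed by the
involution which comes from self-duality. This involution exchanges the
two mixed blocks. So $D^\bullet=D_B^\bullet\oplus D'^\bullet$, where
$D_B^\bullet$ is the analogous complex for $B$, and $D'^\bullet$ is the
sum of $C^\bullet(B,\Theta)$ and of a direct summand of
$C^\bullet(\Theta,\Theta)$. If $Z'$ is the kernel of $D'^1\to D'^2$, we
have therefore
\begin{equation}\label{cocycles}
\dim Z'-\dim D'^0\leq\ext^1(B,\Theta)+\ext^1(\Theta,\Theta).
\end{equation}

Write $\beta=(\beta_B,\gamma_0)\in D^1_B\oplus D'^1$. Let
$\Phi:D^1_B\oplus D'^1\to D'^2$ be the component in $D'^2$ of the
quadratic map defining $\MM_n$. We have $\Phi(\beta',\gamma_0)=0$ for
every $\beta'\in D^1_B$, since this matrix is block diagonal. Choose a
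linear projection $\lambda:D'^1\to Z'$. The map
$$(\beta',\gamma)\longmapsto
\big(\beta',\Phi(\beta',\gamma),\lambda(\gamma)\big)$$
has injective differential at $\beta$, so it is injective near $\beta$.
Hence, near $\beta$, the equations $\lambda(\gamma)=\lambda(\gamma_0)$
cut out in $\MM_n$ the set $\MM_m\times\{\gamma_0\}$. This gives
$\dim_\beta\MM_n\leq\dim_B\MM_m+\dim Z'$. As
$\dim D'^0=\dim G_n-\dim G_m$, the lemma follows from (\ref{cocycles}).
\fin

\subsection{Extensions of a self-dual complex}

Let $B\in\MM_m$ be given by $\beta:W\otimes\OO\to H(1)$. We allow $m=0$,
in which case $B=\OO^2$. Consider a linear complex
$$X:\quad N(-1)\stackrel{\nu}{\longrightarrow}R\otimes\OO
\stackrel{\rho}{\longrightarrow}U(1),\qquad \dim R=\dim N+\dim U .$$
Give $R\oplus W\oplus R^*$ the sum of the form of $W$ and of the
standard symplectic form of $R\oplus R^*$. A matrix of linear forms
$$\widehat\beta=\begin{pmatrix}\rho&s&b\\0&\beta&c\\0&0&\nu^t
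\end{pmatrix}:\ (R\oplus W\oplus R^*)\otimes\OO\longrightarrow
(U\oplus H\oplus N^*)(1)$$
defines a point $\widehat B$ of $\MM_{m+\dim R}$ if and only if
\begin{align}
\rho c^t+sJ\beta^t&=0,\label{first}\\
\rho b^t-b\rho^t+sJs^t&=0.\label{second}
\end{align}
Up to sign, (\ref{first}) says that $(c^t,s)$ is a cocycle of
$C^1(B,X)$. The complex $\widehat B$ has subcomplexes
$X\subset X^\perp$, with
$$X^\perp/X=B,\qquad \widehat B/X^\perp=X^\vee .$$

The one-parameter subgroup with weight $1$ on $R,U$ and weight $-1$ on
$R^*,N^*$ acts with positive weights on $s,c,b$, and it fixes the
diagonal blocks. So $B\oplus X\oplus X^\vee$ lies in the closure of the
orbit of $\widehat B$. By semicontinuity and lemma \ref{sum},
\begin{equation}\label{upper}
\delta(\widehat B)\leq\delta(B)+\ext^1(B,X\oplus X^\vee)
+\ext^1(X\oplus X^\vee,X\oplus X^\vee).
\end{equation}

We say that $X$ {\it resolves} a sheaf $L$ if $\nu$ is injective at
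every point and if, with $K=\coker\nu$, the sequence
$$0\longrightarrow K\stackrel{\rho}{\longrightarrow}U(1)
\longrightarrow L\longrightarrow0$$
is exact. Then $K$ is a vector bundle of the same rank as $U(1)$, so $L$
is pure of dimension 2. We have $X\simeq L[-1]$. The complex $X^\vee$ is
isomorphic to the sheaf
$$Y=\coker(U^*(-1)\to K^\vee)={\cal E}xt^1(L,\OO).$$
A matrix $b'\in U\otimes R\otimes S_1$ will be called {\it symmetric} if
$\rho b'^t=b'\rho^t$. Adding it to $b$ preserves (\ref{second}).

\begin{lemma}\label{free}
Assume that $\beta$ is surjective and that $X$ resolves $L$. Let
$(s,c,b)$ satisfy (\ref{first}) and (\ref{second}). Let $b'$ be a
symmetric matrix such that
$$(s,b'):\ \ker\beta\oplus K^\vee\longrightarrow L$$
is surjective. Then $(s,c,b+\lambda b')$ defines an instanton for all
sufficiently large $\lambda\in\CC$.
\end{lemma}

Divide the last column of $\widehat\beta$ by $\lambda$ and multiply its
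last row by $\lambda$. This does not affect surjectivity. As $\lambda$
tends to infinity, the new matrix tends to
$$\begin{pmatrix}\rho&s&b'\\0&\beta&0\\0&0&\nu^t\end{pmatrix}.$$
The last two rows are surjective with kernel
$(R\otimes\OO)\oplus\ker\beta\oplus K^\vee$. By hypothesis, the first row
maps this kernel onto $U(1)$. So the limit is surjective, and this is an
open condition because $\PP_3$ is compact. \fin

\section{Instantons attached to $d$ planes}\label{planes}

Let $d\geq3$, and let $x_0,x_1,\ldots,x_d$ be linear forms, any four of
which are independent. The indices $i,j,k$ run from $1$ to $d$. Let
$P_i$ be the plane $x_i=0$, and let $\ell_{ij}=P_i\cap P_j$. For a point
$p$, the set $I(p)=\{i\mid p\in P_i\}$ has at most 3 elements. We call
$p$ a {\it vertex} when it has exactly 3. Put $n_d=d(d-2)$.

\subsection{The complex $X_d$}

Consider the vector spaces $\widetilde N$, $\widetilde R$, $U$ generated
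respectively by symbols $g_{ij}$, $r_{ij}$, $e_{ij}$ $(i\neq j)$, with
the only relations $g_{ij}=g_{ji}$ and $e_{ij}=-e_{ji}$. The formulas
$$\nu(g_{ij})=x_ir_{ij}+x_jr_{ji},\qquad \rho(r_{ij})=x_je_{ij}$$
define a linear complex $\widetilde X$. It is the direct sum of the
Koszul complexes of the lines $\ell_{ij}$, so
$\widetilde X\simeq\bigoplus_{i<j}\OO_{\ell_{ij}}(1)[-1]$. Let $\Pi$ be
the direct sum of the complexes $x_i:\OO(-1)\to\OO$, so that
$\Pi\simeq\bigoplus\OO_{P_i}$. We define a morphism $\widetilde X\to\Pi$
by
$$\sum_{i<j}h_{ij}g_{ij}\longmapsto\Big(\sum_{j\neq i}h_{ij}\Big)_i,
\qquad
\sum_{i\neq j}c_{ij}r_{ij}\longmapsto\Big(\sum_{j\neq i}c_{ij}\Big)_i,$$
where $h_{ji}=h_{ij}$. It is surjective in each degree. In degree $-1$,
this holds because $g_{ij}+g_{ik}-g_{jk}$ maps to twice the $i$-th basis
vector. Its kernel is a linear complex
$$X_d:\quad N(-1)\stackrel{\nu}{\longrightarrow}R\otimes\OO
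\stackrel{\rho}{\longrightarrow}U(1)$$
with $\dim N=\binom d2-d$, $\dim R=n_d$ and $\dim U=\binom d2$.

\begin{lemma}\label{sheaves}
The complex $X_d$ resolves a sheaf $L$ such that $\hom(L,L)\leq d$. The
sheaf $Y\simeq X_d^\vee$ is a subsheaf of $\bigoplus\OO_{P_i}(1)$.
\end{lemma}

The coefficient of $r_{ij}$ in $\nu(h)$ is $x_ih_{ij}$. So if $h\in N$
is killed by $\nu(p)$, then $h_{ij}=0$ unless both $i$ and $j$ are in
$I(p)$. Since $I(p)$ has at most 3 elements, the equations
$\sum_jh_{ij}=0$ then force $h=0$. Hence $\nu$ is injective at every
point.

The cohomology sequence of $0\to X_d\to\widetilde X\to\Pi\to0$ shows
that $X_d$ has only one cohomology sheaf $L$, in degree 1, and that
$$0\longrightarrow\bigoplus\OO_{P_i}\longrightarrow L\longrightarrow
\bigoplus\OO_{\ell_{ij}}(1)\longrightarrow0$$
is exact. The sheaf $L$ is pure, and has length one at the generic point
of each $P_i$. Thus $\Hom(L,L)$ is a finite dimensional subalgebra of
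the product of the function fields of the $P_i$, so it is contained in
$\CC^d$. Finally, the dual sequence
$0\to\Pi^\vee\to\widetilde X^\vee\to X_d^\vee\to0$ embeds $Y$ in
${\cal H}^1(\Pi^\vee)=\bigoplus\OO_{P_i}(1)$. \fin

\subsection{Solutions of the equations}

We extend $B=\OO^2$ by $X_d$. There is no matrix $c$ and no equation
(\ref{first}). The matrix $s$ is a pair $(s_1,s_2)$ of elements of
$U\otimes S_1$. Write $\equiv$ for congruence modulo the submodule of
$\Lambda^2U\otimes\bigoplus_k S_k$ generated by the $\rho(r)\wedge u$,
with $r\in R$ and $u\in U$. The equation (\ref{second}) has a solution
$b$ if and only if $s_1\wedge s_2\equiv0$.

Put $\varepsilon_1=x_2e_{12}$, and $\varepsilon_i=x_1e_{i1}$ for $i>1$.
For every $j\neq i$, the difference $\varepsilon_i-x_je_{ij}$ belongs to
$\rho(R)$. For $w\in\CC^d$, define
$$s_1=x_0\sum_{i<j}(i-j)\,w_iw_j\,e_{ij},\qquad
s_2=\sum_kw_k\,\varepsilon_k .$$

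\begin{lemma}\label{wedge}
For every $w$, we have $s_1\wedge s_2\equiv0$.
\end{lemma}

First, $e_{ij}\wedge\varepsilon_i\equiv x_je_{ij}\wedge e_{ij}=0$, and
in the same way $e_{ij}\wedge\varepsilon_j\equiv0$. Next, for distinct
$i,j,k$,
$$e_{ij}\wedge\varepsilon_k\equiv x_j\,e_{ij}\wedge e_{kj}
=x_j\,e_{jk}\wedge e_{ij}\equiv e_{jk}\wedge\varepsilon_i .$$
So the class of $e_{ij}\wedge\varepsilon_k$ is invariant under cyclic
permutations of the indices, and
$$s_1\wedge s_2\equiv x_0\sum_{i<j<k}w_iw_jw_k
\big((i-j)+(j-k)+(k-i)\big)\,e_{ij}\wedge\varepsilon_k=0 .$$
\fin

Let $\FF_d$ be the set of pairs $(w,b)$ satisfying (\ref{second}). By
the lemma, it is an affine bundle over $\CC^d$, modelled on the space of
symmetric matrices. So $\FF_d$ is irreducible. It comes with a morphism
to $\MM_{n_d}$.

Each triple of indices gives symmetric matrices. Indeed, put
$$b_{ijk}=e_{ij}\otimes(r_{kj}-r_{ki})+e_{jk}\otimes(r_{ik}-r_{ij})
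+e_{ki}\otimes(r_{ji}-r_{jk})\ \in U\otimes R .$$
The tensor $(1\otimes\rho)(b_{ijk})$ is the sum of
$-x_j(e_{ij}\otimes e_{jk}+e_{jk}\otimes e_{ij})$ and of its two cyclic
permutations. Hence $y\,b_{ijk}$ is symmetric for every linear form $y$.

\begin{proposition}\label{exist}
A general point of $\FF_d$ defines an $n_d$-instanton.
\end{proposition}

It is enough to find one such point. Take $w=(1,\ldots,1)$. We check the
hypothesis of \ref{free} for $b'=\sum y_{ijk}b_{ijk}$, where the
$y_{ijk}$ are general linear forms. At a point $p$, this hypothesis
means that a linear form $\xi\in U^*$ must vanish if
\begin{equation}\label{test}
\xi\circ\rho(p)=0,\qquad \xi(s_1(p))=\xi(s_2(p))=0,\qquad
b'(p)^t\xi\in\nu(p)N .
\end{equation}
Put $\xi_{ij}=\xi(e_{ij})$ and $I=I(p)$, and evaluate all linear forms
at a vector representing $p$. The first condition says that
$\mu_i=x_j\xi_{ij}$ does not depend on $j\neq i$. We then have
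$x_i\mu_i=-x_j\mu_j$ for all $i\neq j$. As $d\geq3$, this implies
$x_i\mu_i=0$, so $\mu_i=0$ for $i\notin I$.

If $|I|\leq1$, the equation $\xi(s_2)=\sum\mu_i=0$ shows that all the
$\mu_i$ vanish. If $|I|\geq2$ they also vanish, since we can compute
$\mu_i$ with some $j\in I$. In all cases we obtain that $\xi_{ij}=0$
unless both $i$ and $j$ are in $I$.

Thus $\xi=0$ if $|I|\leq1$. If $I=\{i,j\}$, then
$\xi(s_1)=(i-j)x_0\xi_{ij}$, so $\xi=0$ unless $x_0(p)=0$. Up to now
$b'$ was arbitrary, and only finitely many points remain. At each of
them, surjectivity is an open condition on $b'$. So it suffices to find
a suitable $b'$ for each point separately.

\smallskip
a) Let $p$ be the vertex with $I=\{i,j,k\}$. Take $b'=y\,b_{ijk}$ with
$y(p)=1$. The coefficients of $r_{kj}$, $r_{ik}$, $r_{ji}$ in
$b'(p)^t\xi$ are $\xi_{ij}$, $\xi_{jk}$, $\xi_{ki}$. These coefficients
vanish on $\nu(p)N$. So (\ref{test}) gives $\xi=0$.

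\smallskip
b) Let $I=\{i,j\}$. Choose $k\notin I$, and take $b'=y\,b_{ijk}$ with
$y(p)=1$. Then $b'(p)^t\xi=\xi_{ij}(r_{kj}-r_{ki})$. If this equals
$\nu(p)h$ with $h\in N$, then
$$h_{kj}=-h_{ki}=\xi_{ij}/x_k,\qquad
h_{ai}=h_{aj}=0\quad\mbox{for }a\notin\{i,j,k\}.$$
The equations of $N$ for the indices $i$ and $j$ read
$h_{ij}+h_{ki}=h_{ij}+h_{kj}=0$. So $h_{ki}=h_{kj}$, and $\xi=0$. \fin

\subsection{A lower bound for the dimension}

\begin{proposition}\label{lower}
If $E$ is an instanton defined by a point of $\FF_d$, then
$$\delta(E)\geq\binom d3-7d .$$
\end{proposition}

Write $X=X_d$. Keep $w$ fixed, and replace $b$ by
$b+x_0\sum_{i<j<k}z_{ijk}b_{ijk}$. This gives a morphism from a
neighbourhood of $0$ in $\CC^{\binom d3}$ to $I_{n_d}$. The rank of its
differential is a lower bound for $\delta(E)$. Only the blocks of the
complex which go from $X^\vee$ to $X$ vary. So the differential at $0$
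factors as
$$\CC^{\binom d3}\longrightarrow\Ext^1(X^\vee,X)\longrightarrow
\Ext^1(E,X)\longrightarrow\Ext^1(E,E).$$

Let us show that the first map is injective. For $i<j<k$, let $p$ be the
vertex $P_i\cap P_j\cap P_k$. Let $\xi\in U^*$ be the coefficient of
$e_{ij}$, and let $\eta\in R^*$ be the coefficient of $r_{kj}$. We have
$\xi\circ\rho(p)=0$ and $\eta\circ\nu(p)=0$. The component
$R^*\otimes\OO\to U(1)$ of a coboundary has the form $\rho g+g'\nu^t$,
so its value at $p$ is killed by $\xi\otimes\eta$. On the cocycle given
by $z$, the same functional takes the value $x_0(p)z_{ijk}$, and
$x_0(p)\neq0$. So this cocycle is a coboundary only for $z=0$.

The kernel of the second map has dimension at most $\hom(X^\perp,X)$.
The complex $X^\perp$ is an extension of $\OO^2$ by $X\simeq L[-1]$, and
$\Hom(\OO,L[-1])=0$. So this dimension is at most $\hom(L,L)\leq d$.

The kernel of the third map has dimension at most $\hom(E,E/X)$. The
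complex $E/X$ is an extension of $Y$ by $\OO^2$, and $\Hom(E,\OO)=0$. By
\ref{sheaves} and (\ref{plane}), this dimension is at most
$\hom(E,Y)\leq\sum_ih^0E_{P_i}(1)\leq6d$. \fin

\subsection{Adding a plane}

\begin{proposition}\label{step}
Let $E$ be an instanton defined by a point of $\FF_d$, and let $x_{d+1}$
be a general linear form. Then a general point of $\FF_{d+1}$ defines an
instanton $E'$ such that
$$\delta(E')\leq\delta(E)+5(d+4)^2 .$$
\end{proposition}

Put $P=P_{d+1}$ and $\ell_i=P\cap P_i$ for $i\leq d$. As $P$ is general,
$\ell_i$ is a general line of $P_i$, so $E$ is trivial on it.

The complex $X_d$ is a subcomplex of $X_{d+1}$; let $T$ be the quotient.
If $E$ is defined by $(w,b)$, we regard $b$ as a tensor for $X_{d+1}$ by
means of this inclusion, and we put $w_{d+1}=0$. This does not change
$s_1$ and $s_2$. So we obtain a point of $\FF_{d+1}$, whose complex we
call $A$. Since $\FF_{d+1}$ is irreducible, \ref{exist} and
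semicontinuity show that its general point is an instanton $E'$ with
$\delta(E')\leq\delta(A)$.

Split the three vector spaces of $X_{d+1}$ as $N\oplus N_T$,
$R\oplus R_T$ and $U\oplus U_T$. The matrix of $A$ is that of
$E\oplus T\oplus T^\vee$, with two additional blocks $R_T\to U(1)$ and
$R^*\to N_T^*(1)$. Consider the one-parameter subgroup with weight $-1$
on $R_T,U_T$ and weight $1$ on $R_T^*,N_T^*$. It acts with weight 1 on
these two blocks, and it fixes the others. With $\Theta=T\oplus T^\vee$,
lemma \ref{sum} gives
\begin{equation}\label{degenerate}
\delta(E')\leq\delta(A)\leq\delta(E\oplus\Theta)\leq
\delta(E)+\ext^1(E,\Theta)+\ext^1(\Theta,\Theta).
\end{equation}

It remains to bound the last two terms. Let
$\Lambda_i\simeq\OO_{\ell_i}(1)[-1]$ be the Koszul complex of $\ell_i$;
it is isomorphic to its dual. The definitions of $X_d$ and $X_{d+1}$
give an exact sequence of complexes
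$$0\longrightarrow T\longrightarrow\bigoplus_{i\leq d}\Lambda_i
\longrightarrow[\OO(-1)\stackrel{x_{d+1}}{\longrightarrow}\OO]
\longrightarrow0 .$$
So in the derived category, $\Theta$ is an iterated extension of two
copies of each $\Lambda_i$, of $\OO_P[-1]$, and of its dual $\OO_P(1)$.
By (\ref{plane}),
$$\ext^1(E,\Theta)\leq2\sum_ih^0E_{\ell_i}(1)+h^0E_P+h^1E_P(1)
\leq8d+2+n_d .$$
The lines $\ell_i$ are distinct and lie in $P$. The Koszul resolutions
give the following values of $\ext^1$, where the first argument is read
in the left column:
$$\begin{array}{c|ccc}
 &\Lambda_j&\OO_P[-1]&\OO_P(1)\\ \hline
\Lambda_i&1\ (i\neq j),\quad 4\ (i=j)&1&3\\
\OO_P[-1]&3&3&0\\
\OO_P(1)&1&0&3
\end{array}$$
Hence $\ext^1(\Theta,\Theta)\leq4(d^2+3d)+16d+6$. The sum of the two
bounds is $5d^2+34d+8$, which is less than $5(d+4)^2$. \fin

\begin{corollary}\label{sequence}
For every $d\geq3$ there is a component of $I_{d(d-2)}$, of dimension
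$\delta_d$, in such a way that
$$\delta_3=21,\qquad \delta_d\geq\binom d3-7d,\qquad
\delta_{d+1}\leq\delta_d+5(d+4)^2 .$$
\end{corollary}

Start with an instanton $E_3$ given by $\FF_3$. Choose the forms
$x_4,x_5,\ldots$ and the instantons $E_4,E_5,\ldots$ successively by
\ref{step}, and put $\delta_d=\delta(E_d)$. The lower bound is
\ref{lower}. We have $\delta_3=21$ because $I_3$ is irreducible of
dimension 21 (Cf [E-S]). \fin

\section{Raising $c_2$ along a quadric}\label{quadric}

The components of \ref{sequence} lie in different moduli spaces. We now
carry them into the same $I_n$, with bounds on both sides for the change
of dimension.

\subsection{The complex of $\OO_Q(1,j)$}

Let $Q\simeq\PP_1\times\PP_1$ be a smooth quadric. Let $\pi:Q\to\PP_1$
be the projection with $\pi^*\OO(1)=\OO_Q(0,1)$. In this section,
$j\geq3$ is an integer and $L=\OO_Q(1,j)$.

The sheaf $L(-1)$ is $0$-regular, and $h^0L(-2)=0$. So the module
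$\bigoplus_kH^0L(k)$ has a linear resolution. Its length is at most 2,
because the module has depth at least 2. We obtain an exact sequence
$$0\longrightarrow N(-1)\stackrel{\nu}{\longrightarrow}R\otimes\OO
\stackrel{\rho}{\longrightarrow}U(1)\longrightarrow L\longrightarrow0,$$
with $\dim U=j$, $\dim R=4j-h^0L=2j-2$ and $\dim N=j-2$. The sheaf $L$
has local projective dimension 1, so $K=\coker\nu$ is locally free. Thus
we have a linear complex $X$ which resolves $L$, and
$X^\vee\simeq Y=\OO_Q(1,2-j)$.

\begin{lemma}\label{solve}
For this complex, the equation (\ref{second}) has a solution $b$ for
every $s$. Every element of $\Hom(Y,L)=H^0\OO_Q(0,2j-2)$ is induced by a
symmetric matrix.
\end{lemma}

Let $Z$ be the kernel of the map
$U\otimes K(1)\to(\Lambda^2U)(2)$ given by $b\mapsto\rho b^t-b\rho^t$.
Locally, $\rho:K\to U(1)$ has the matrix ${\rm diag}(1,\ldots,1,q)$,
where $q$ is an equation of $Q$. So this map is surjective. A local
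section $b$ of $Z$ induces a morphism $Y\to L$, given by the class
modulo $q$ of its last diagonal entry. This entry is arbitrary. It is
divisible by $q$ if and only if $b=\rho\sigma$, with $\sigma$ a section
of ${\rm Sym}^2K$. So we have an exact sequence
$$0\longrightarrow{\rm Sym}^2K\longrightarrow Z\longrightarrow
\OO_Q(0,2j-2)\longrightarrow0 .$$
The resolution
$$0\to(\Lambda^2N)(-2)\to(N\otimes R)(-1)\to{\rm Sym}^2R\otimes\OO
\to{\rm Sym}^2K\to0$$
shows that ${\rm Sym}^2K$ has no higher cohomology. Hence $H^1Z=0$, and
$H^0Z$ maps onto $H^0\OO_Q(0,2j-2)$. Both assertions follow, because
every section of $U\otimes K(1)$ lifts to $U\otimes R\otimes S_1$. \fin

For two line bundles $M,M'$ on $Q$, the local-to-global spectral
sequence gives
$$\ext^i(M,M')\leq h^i(M'\otimes M^{-1})
+h^{i-1}(M'\otimes M^{-1}(2,2)).$$
As $Y\otimes L^{-1}=\OO_Q(0,2-2j)$, we deduce:
\begin{equation}\label{exts}
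\begin{array}{lll}
\ext^1(X,X)\leq9,&\ext^1(Y,X)\leq2j-1,&\hom(X,X)=1,\\[2pt]
\ext^1(Y,Y)\leq9,&\ext^1(X,Y)\leq6j-15,&\hom(X,Y)\leq2j-3.
\end{array}
\end{equation}

\begin{lemma}\label{sections}
Let $B$ be an $m$-instanton which is trivial on a general line of each
ruling of $Q$. Assume that $j\geq m$. Then
$$\hom(X,B)=0,\qquad\ext^1(B,X)\leq4j+4,\qquad
\ext^1(B,Y)=4j-12+2m .$$
Furthermore, some extension $\widehat B$ of $B$ by $X$ is an instanton.
\end{lemma}

Write $\pi_*B_Q(1,0)=\bigoplus_{i=1}^4\OO_{\PP_1}(a_i)$. The sheaf
$R^1\pi_*B_Q(1,0)$ has some finite length $\tau$. As
$\chi B_Q(1,0)=4-2m$, we have $\sum a_i=\tau-2m$. The bundle $B_Q(1,-1)$
has no sections on a general line of the other ruling, so all the $a_i$
are at most $0$. Since $B\simeq B^\vee$, the three groups are
respectively $H^0(B\otimes Y)$, $H^0(B\otimes L)$ and $H^1(B\otimes Y)$.
The first vanishes, the second has dimension at most $4(j+1)$, and the
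third has dimension $\sum(j-3-a_i)+\tau=4j-12+2m$.

At most one of the $a_i$ is less than $-m$, and $j\geq m$. So on a
general fibre $F$ of $\pi$, the global sections of $B\otimes L$ span a
subspace of dimension at least 3 in $H^0B_F(1)\simeq\CC^2\otimes\CC^2$.
Such a subspace contains a tensor of rank 2, that is, a section without
zeros on $F$. We obtain a morphism $B\to L$ which is surjective outside
finitely many fibres of $\pi$.

As $\Hom(B,L)=\Ext^1(B,X)$, this morphism is induced by a solution
$(s,c)$ of (\ref{first}). By \ref{solve}, we can solve (\ref{second}).
We can also find a symmetric $b'$ inducing a section of $\OO_Q(0,2j-2)$
which does not vanish on those fibres. Then lemma \ref{free} applies.
\fin

\subsection{Comparison of components}

\begin{proposition}\label{transfer}
Let $m\geq3$, and let $\CO$ be a component of $I_m$. For every
$n\geq3m$ with $n\equiv m$ modulo 2, there is a component $\CO'$ of
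$I_n$ such that
$$\dim\CO-n\leq\dim\CO'\leq\dim\CO+8n .$$
\end{proposition}

Define $j$ by $n=m+2j-2$, so that $j\geq m$. Choose a bundle of $\CO$,
two distinct coplanar lines on which it is trivial, and a smooth quadric
$Q$ containing them. The preimage of $\CO$ in $\MM_m^0$ is irreducible.
It has a dense open subset $\Omega$ on which the following hold:
\begin{itemize}
\item[-] the bundle $B$ satisfies the hypothesis of \ref{sections};
\item[-] $B$ lies on no other component, so $\delta(B)=\dim\CO$;
\item[-] the space of solutions of (\ref{first}) has constant dimension.
\end{itemize}
By \ref{solve}, the quadruples $(\beta,s,c,b)$ with $\beta\in\Omega$
which satisfy (\ref{first}) and (\ref{second}) form an affine bundle
over a vector bundle over $\Omega$. Let $\Omega'$ be the open subset
where $\widehat B$ is an instanton. It is irreducible, and by
\ref{sections} it dominates $\CO$. Let $\CO'$ be a component of $I_n$
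containing its image.

For the upper bound, we apply (\ref{upper}) at a point of $\Omega'$.
With \ref{sections} and (\ref{exts}), we get
\begin{align*}
\dim\CO'-\dim\CO&\leq(4j+4)+(4j-12+2m)+18+(2j-1)+(6j-15)\\
&=8n-6m+10\leq8n .
\end{align*}

For the lower bound, fix an instanton $E$ in the image of $\Omega'$,
together with its self-dual complex. Any $B$ which has $E$ as an
extension by $X$ is of the form $\iota(X)^\perp/\iota(X)$ for some
$\iota\in\Hom(X,E)$. The $\iota$ which are injective in each degree,
have isotropic image and give an instanton form a locally closed subset
of $\Hom(X,E)$. This subset maps algebraically to $I_m$. So these
bundles $B$ lie in a constructible set of dimension at most
$$\hom(X,E)\leq\hom(X,X)+\hom(X,B)+\hom(X,Y)\leq2j-2\leq n .$$
Thus the image of $\Omega'$ in $\CO\times\CO'$ dominates $\CO$, and its
fibres over $\CO'$ have dimension at most $n$. This gives
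$\dim\CO\leq\dim\CO'+n$. \fin

\section{Applications to moduli spaces}\label{applications}

\subsection{The dimensions of the components of $I_n$}

\begin{theorem}\label{main}
For every $n\geq 1$ and every real number $t$ with
$0\leq t\leq n^{3/2}/32$, the space $I_n$ has an irreducible component
$\CO$ such that $t-2n\leq \dim\CO<t+12n$.
\end{theorem}

If $n<1000$, then $t<n$, and the component of dimension $8n-3$ is
suitable. So assume that $n\geq1000$, and put $y=\sqrt{n/3}>18$. Call
$d$ {\it admissible} if $3\leq d\leq y+1$ and $d\equiv n$ modulo 2. For
such a $d$, the integer $n_d=(d-1)^2-1$ has the parity of $n$, and
$3n_d\leq n$. By \ref{sequence} and \ref{transfer}, the space $I_n$ has
a component whose dimension $D_d$ satisfies
$$\delta_d-n\leq D_d\leq\delta_d+8n .$$
The sequence $(D_d)$ has the following three properties.

\smallskip
a) For the smallest admissible $d$, which is 3 or 4, we have
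$\delta_d\leq21+245$. So $D_d<9n$.

\smallskip
b) If $d$ and $d+2$ are admissible, then $d+5\leq y+4$. As $y>18$,
$$D_{d+2}-D_d\leq9n+10(y+4)^2\leq9n+15y^2=14n .$$

c) For the largest admissible $d$, we have $d-2>y-3$. So
$$D_d\geq\frac{(y-3)^3}6-7(y+1)-n\geq\frac{y^3}6-\frac n2-\frac n2-n
\geq\frac{n^{3/2}}{32}-2n .$$

By c), there is a smallest admissible $d$ such that $D_d\geq t-2n$. If
it is the first admissible integer, then $D_d<t+12n$ by a). Otherwise
$D_{d-2}<t-2n$, and $D_d<t+12n$ by b). \fin

\begin{corollary}\label{number}
For every $n\geq1$, the space $I_n$ has more than $\sqrt n/448$
irreducible components of pairwise distinct dimensions.
\end{corollary}

Apply the theorem with $t=14kn$, for the integers $k$ such that
$0\leq k\leq\sqrt n/448$. The corresponding intervals $[t-2n,t+12n)$ are
disjoint. \fin

\subsection{Some remarks}

\begin{remark}\label{explicit}
The space $I_{2400}$ has a component of dimension at least $19250$,
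whereas $8n-3=19197$.
\end{remark}

This is \ref{exist} and \ref{lower} for $d=50$. So the contradiction
with [Ti2] and [J-V] depends neither on lemma \ref{sum} nor on
\S\ref{quadric}.

\bigskip
We have not tried to optimize the constants, and we do not determine the
true order of growth of the number of components. Since $\MM_n$ is
defined by $5n(n-1)$ quadrics, B\'ezout's theorem bounds this number by
$2^{5n(n-1)}$, which is far from \ref{number}. Our method separates
components only by their dimensions, and it knows these only up to an
error of order $n$. It does not describe their general members, and it
does not decide whether they are reduced or whether $I_n$ is connected.

\end{document}
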